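\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}
\newcommand{\W}{\mathscr{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ga}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Threshold}[Lemma]{The energy threshold}
\newtheorem{Energy}[Lemma]{Energy inequality}
\begin{document}
\title{Immersed and Branched Willmore Minimizers\\ of Prescribed Conformal Class}
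\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{titlepage}
\maketitle
\tableofcontents
\end{titlepage}

\section{Introduction}

The Willmore energy $\W(f)=\int|H|^2dA$ of a closed surface in $\R^n$ is invariant under M\"obius transformations, and it is natural to minimize it among the conformal maps of a given compact Riemann surface $X$. Schmidt \cite{Sch} proved that for $n=3,4$ the minimum is attained by a smooth conformal map; a new proof is given in \cite{OS}. He left open whether the minimizers are immersions, and what happens for $n\geq5$. Kuwert and Li \cite{KL} and Rivi\`ere \cite{Ri} obtained weak branched minimizers for every $n$. By their work and that of Kuwert and Sch\"atzle \cite{KS}, these are smooth embeddings if the infimum is less than $8\pi$. Every torus is a branched double cover of the round sphere, with energy $8\pi$. Lamm and Sch\"atzle \cite{LS} smoothed this cover in $\R^4$ and showed that the infimum over conformal immersions is at most $8\pi$. The strict inequality was known for some tori, among them the rectangular ones \cite{DMSS}. The question whether every conformal class contains an immersed minimizer is raised in the introduction of \cite{LS}.

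We determine all genera $g$ and dimensions $n\geq 3$ for which the minimum over conformal maps is always attained by an immersion. \emph{This is the case if and only if $g=0$, or $g=1$ and $n\geq5$.} In particular, every conformal class of tori has an embedded minimizer in $\R^n$, $n\geq5$, with energy strictly less than $8\pi$. In $\R^3$ and $\R^4$ there are tori whose only minimizers are branched double covers of round spheres. More precisely, for fixed $x\in[0,\frac12]$ and large $y$, this happens for the torus of modulus $x+iy$ in $\R^3$ exactly if $x\neq0$, and in $\R^4$ exactly if $0<x<\frac14$. We also find, for every $n\geq3$, Riemann surfaces on which the infimum over conformal immersions is not attained.

In the second section we construct explicit normal variations of the double cover. The third section contains a lemma on the $\wp$--function, which is proved by complex dynamics. We use it in the fourth section to combine three of these variations into one which removes the branch points and lowers the energy. The fifth section proves an inequality for maps of a long cylinder into the sphere. In the sixth section we apply it to the Gauss maps of long tori in $\R^4$ and obtain the lower bound $8\pi$. Degenerating surfaces in $\R^3$ with limiting energy $8\pi$ were classified by Scharrer, Schlierf and West \cite{SSW}. In $\R^4$ there are more limits, some of them branched, and the sign of an exponentially small term has to be determined. The seventh section treats higher genus. There the lower bound is a short deduction from results of Li and Yau \cite{LY} and of Nayatani and Shoda \cite{NS}. The main theorems are stated and proved in the last section.

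By a \emph{conformal map} we mean a smooth map of finite energy which is a conformal immersion off a finite set, and which satisfies $\partial f=z^m(c+o(1))$ with $c\neq0$ near each point of this set. The mean curvature vector $H$ is half the trace of the second fundamental form $A$, so a round sphere has energy $4\pi$. For maps into $S^n$ the energy is $\int(1+|H|^2)dA$. We write
$$X_{L,\theta}=\C/\bigl(2\pi i\Z+(L+i\theta)\Z\bigr),\qquad z=t+i\varphi,\qquad S^1=\R/2\pi\Z .$$
This torus has modulus $(-\theta+iL)/2\pi$. A \emph{band} is a set $[t,t+1]\times S^1$. We shall use the following known facts.

\begin{Threshold}\label{threshold}\hfill
\begin{description}
\item[(i)] \cite{LY,Si} A conformal map which is not an embedding has $\W\geq8\pi$.
\item[(ii)] \cite{KS,KL,Ri} If $X$ has a conformal immersion into $\R^n$ with $\W<8\pi$, then the minimum of $\W$ over the conformal maps $X\to\R^n$ is attained by a smooth embedding.
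\item[(iii)] \cite{LS} A conformal map of a torus into $\R^4$ with $\W=8\pi$ is an embedding or a branched double cover of a round sphere.\qed
\end{description}
\end{Threshold}

\section{Variations of the double cover}\label{section variations}

Every torus has the form $X=\C/2\Gamma$ with a lattice $\Gamma$. Let $\wp$ and $\zeta$ be the Weierstra{\ss} functions of $\Gamma$, let $\omega_1,\omega_2,\omega_3$ be its half periods, and let $e_k=\wp(\omega_k)$. In Sections~\ref{section variations}--\ref{section below}, $(j,k,l)$ is a permutation of $(1,2,3)$. Put
$$D_k=(e_k-e_j)(e_k-e_l),\qquad
I=\frac{\sum e_k|D_k|^{-1}}{\sum|D_k|^{-1}},\qquad
\mu=\frac{\pi}{\operatorname{area}(\C/\Gamma)}.$$
By Legendre's relation there is a number $\eta$ such that $\zeta(z)-\eta z-\mu\bar z$ is $\Gamma$--periodic.

A function $u$ has \emph{type} $\chi$ if $u(z+\gamma)=\chi(\gamma)u(z)$ for all $\gamma\in\Gamma$. The odd meromorphic functions
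$$\wp_k=\sqrt{\wp-e_k}=z^{-1}-\tfrac12e_kz+O(z^3)$$
have as types the three non--trivial characters $\chi_k:\Gamma\to\{\pm1\}$, and $\wp_k'=-\wp_j\wp_l$. Choose $c_k$ with $c_k^2=1/D_k$ and put $\Phi=(c_1\wp_1,c_2\wp_2,c_3\wp_3)$. A dot denotes the complex bilinear product. From $\sum1/D_k=\sum e_k/D_k=0$, $\sum e_je_l/D_k=1$ and $\wp_k''=(2\wp+e_k)\wp_k$ we get
\begin{equation}\label{Phi}
\Phi\cdot\Phi=0,\qquad\Phi'\cdot\Phi'=1,\qquad\Phi'''=3\wp\Phi'+\tfrac32\wp'\Phi .
\end{equation}
The vector
$$N=\Phi'-\Phi\,\partial\log|\Phi|^2$$
satisfies $N\cdot\Phi=N\cdot\bar\Phi=0$ and $N\cdot N=1$. Hence it is real, and differentiation of these equations gives $\partial N=-\bar\Phi/|\Phi|^2$. Since $N$ is determined up to sign by the line $[\Phi]$, it extends to a conformal map $X\to S^2$. The induced metric is $2|\Phi|^{-2}|dz|^2$. So $N$ has simple branch points at the four points of $\Gamma/2\Gamma$ and no others, and it is a double cover. It is even, and $N_k$ has type $\chi_k$.

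Let $\Delta_N$ and $dA$ belong to the induced metric. The second variation of $\W$ at a round sphere \cite{We} leads to the form
$$Q(u)=\int_X\Delta_Nu\cdot(\Delta_N+2)u\,dA .$$
We construct variations from support functions of minimal surfaces, as in \cite{EK,MR}.

\begin{Lemma}\label{variations}
For $k\in\{1,2,3\}$ and $B\in\C$ put
$$v=\frac{\eta+e_k}{D_k}B+\frac{\mu}{|D_k|}\bar B,\qquad a=B+(I-e_k)v .$$
There is an odd real analytic function $u:X\to\R$ of type $\chi_k$ with
$$u=\re(az)+O(|z|^3),\qquad Q(u)=16\pi\re(av).$$
The real linear map $B\mapsto a$ has positive determinant.
\end{Lemma}

\begin{proof}
Put $q=(B-3v(\wp+e_k))\wp_k$. The function $q\Phi$ is even about every lattice point, so it has an odd meromorphic primitive $Z$ on $\C$. Since $\wp_k\wp_j=-\wp_l'$, the component $Z_j$ is an odd polynomial in $\wp_l$ and has type $\chi_j\chi_k$. The same holds with $j$ and $l$ exchanged. The identity $3(\wp^2-e_k^2)=\frac12\wp''-D_k$ gives
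$$Z_k=c_k\bigl(vD_kz-B(\zeta+e_kz)-\tfrac12v\wp'\bigr).$$
By the choice of $v$, this differs from a $\Gamma$--periodic function by the imaginary function $\mu(\overline{c_kB}z-c_kB\bar z)$. Therefore $y=\re Z\cdot N$ is odd and has type $\chi_k$. Off $\Gamma$ we have $\partial y=\re Z\cdot\partial N$ and $\bar\partial\partial y=\re Z\cdot\bar\partial\partial N$. Thus $(\Delta_N+2)y=0$.

For the even function $w=Z\cdot\Phi$, equations \eqref{Phi} give
$$y=\re\bigl(w'-w\,\partial\log|\Phi|^2\bigr),\qquad q=-w'''+3\wp w'+\tfrac32\wp'w .$$
The last operator maps $z^m$ to $-(m+1)(m-1)(m-3)z^{m-3}+O(z^{m+1})$. Since $q=-3vz^{-3}+(B-\frac32e_kv)z^{-1}+O(z)$, we obtain
$$w=v+\tfrac13\bigl(B-\tfrac32e_kv\bigr)z^2+O(z^4).$$
The function $\partial\log|\Phi|^2+z^{-1}=-Iz+O(|z|^3)$ is real analytic near $0$. Hence $u=y-\re(v\wp_k)$ is real analytic and has the stated expansion. It satisfies $(\Delta_N+2)u=-2\re(v\wp_k)$. The four poles of $\wp_k$ contribute equally to
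$$Q(u)=-8\re\Bigl(v\int_X\wp_k\,\bar\partial\partial u\,d^2z\Bigr)=32\pi\re\bigl(v\,\partial u(0)\bigr)=16\pi\re(av).$$

Suppose that $a=0$. Then $u$ vanishes to third order on $\Gamma$, and Bochner's formula gives $0=Q(u)=2\int|\nabla^2u-\frac12(\Delta_Nu)g|^2dA$ without boundary terms. So the gradient of $u$ is a bounded conformal vector field on $X$, and hence constant. It has type $\chi_k$, so it vanishes. Thus $u=0$, $v=0$ and $B=0$. The determinant is therefore never zero. It depends continuously on the pair $(\Gamma,\omega_k)$, and these pairs form a connected space. If $\Gamma$ is rectangular and $e_k$ is the middle root, then $I=e_k$ and $a=B$. So the determinant is always positive.
\end{proof}

\section{Fixed points of an anti--meromorphic map}

The next lemma is proved by the method of Bergweiler and Eremenko \cite{BE}. The fixed points of the map $h$ below are the critical points of a sum of two Green functions, which were studied by Chen, Fu and Lin \cite{CFL}. We include a proof, since we need the case of equality.

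\begin{Lemma}\label{fatou}
There is no $p\in\C$ with $|\wp(p+\omega_k)+\eta|\leq\mu$ for all $k=1,2,3$.
\end{Lemma}

\begin{proof}
Suppose there is one, and put
$$h(z)=\frac1{2\mu}\,\overline{\zeta(z+p)+\zeta(z-p)-2\eta z}.$$
The function $h(z)-z$ is odd and $\Gamma$--periodic. So $h$ commutes with the group of maps $z\mapsto\pm z+\gamma$, $\gamma\in\Gamma$. The points $\omega_k$ are not poles. They are fixed by $h$, and $|\bar\partial h(\omega_k)|\leq1$. The critical points of $h$ are the zeros of $\wp(z+p)+\wp(z-p)+2\eta$. This is a non--constant rational function of $\wp(z)$ of degree at most two, so the critical points form at most two orbits of the group. We show that for each $k$ the iterates of some critical point converge to $\omega_k$. These three critical points lie in different orbits of the group, which is a contradiction.

Let $\Omega$ be the interior of the set of points whose iterates avoid the poles and converge to $\omega_k$. Then $h^{-1}(\Omega)=\Omega$, and the components of $\Omega$ are hyperbolic. By periodicity, $h(z)$ can stay bounded for $z\to\infty$ only if the distance from $z$ to the poles tends to zero. Hence every component of the preimage of a disc is bounded and is mapped properly onto the disc.

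If $\Omega$ contains no critical point, then $h:\Omega\to\Omega$ is therefore a covering, and so a local isometry of the hyperbolic metric. If $|\bar\partial h(\omega_k)|<1$, this is false at $\omega_k\in\Omega$. Otherwise $h\circ h$ has derivative $1$ at $\omega_k$. It is not the identity, because $h$ is not injective. By the Leau--Fatou theorem, $\Omega$ contains a conformal copy of the half plane $\re w>0$ on which $h\circ h$ acts by $w\mapsto w+1$. There the hyperbolic density of $\Omega$ is periodic and at most $1/\re w$, which is impossible.
\end{proof}

\section{Tori with energy below $8\pi$}\label{section below}

We call an odd smooth map $u:X\to\R^r$ \emph{admissible} if $\partial u\cdot\partial u=0$ and $\partial u\neq0$ at all points of $\Gamma$.

\begin{Proposition}\label{negative}
For every lattice there is an admissible $u:X\to\R^3$ with $Q(u)<0$. If for some $k$ both numbers $e_k\pm\sqrt{D_k}$ lie outside the disc $|x+\eta|\leq\mu$, then there is such a map into $\R^2$.
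\end{Proposition}

\begin{proof}
By Lemma~\ref{variations} we may use $a$ as parameter and write
$$\re(av)=Q_k(a)=\alpha_k|a|^2+\re(\beta_ka^2).$$
It suffices to find three, respectively two, pairs $(k_m,a_m)$ with
\begin{equation}\label{pairs}
\sum a_m^2=0,\qquad\sum Q_{k_m}(a_m)<0 .
\end{equation}
The corresponding functions are then the components of $u$.

Let $K_k=\{c:|c+\beta_k|\leq\alpha_k\}$. This is the set of all $c$ such that $Q_k(a)+\re(ca^2)\geq0$ for every $a$. We claim that
\begin{equation}\label{discs}
c\in K_k,\quad\wp(p)=I+1/c\qquad\Longrightarrow\qquad|\wp(p+\omega_k)+\eta|\leq\mu ,
\end{equation}
where $p=0$ if $c=0$. Put $d=1+c(I-e_k)$ and $b=v+ca=cB+dv$. Then $\re(ab)\geq0$ for all $a$, so the real linear map $a\mapsto\bar b$ has non--negative determinant. Hence $B\mapsto b$ has non--positive determinant, which means
$$|cD_k+d(\eta+e_k)|\leq\mu|d| .$$
In particular $d\neq0$. Now \eqref{discs} follows from the addition formula $\wp(p+\omega_k)=e_k+D_k/(\wp(p)-e_k)=e_k+cD_k/d$.

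By Lemma~\ref{fatou}, $K_1\cap K_2\cap K_3$ is empty. Consider the convex cone in $\C\times\R$ generated by all points $(a^2,Q_k(a))$. If it did not contain $(0,-1)$, separation would give $(c,\sigma)\neq0$ with $\sigma\geq0$ and $\re(ca^2)+\sigma Q_k(a)\geq0$ for all $k$ and $a$. Then $\sigma>0$, and $c/\sigma$ would lie in all three sets $K_k$. So the cone contains $(0,-1)$. By Carath\'eodory's theorem three generators suffice, and this is \eqref{pairs}.

For the second statement, if $\alpha_j<0$ we take the pairs $(j,1)$ and $(j,i)$, and likewise if $\alpha_l<0$. Otherwise $K_j$ and $K_l$ are closed discs. By \eqref{discs}, a common point gives $x,x'$ in the disc $|x+\eta|\leq\mu$ with $(x-e_k)(x'-e_k)=D_k$. In the coordinate $(x-e_k-\sqrt{D_k})/(x-e_k+\sqrt{D_k})$ these two points are opposite, while the disc omits $0$ and $\infty$. This is impossible by convexity. Thus $\alpha_j+\alpha_l<|\beta_j-\beta_l|$, and $Q_j(a)+Q_l(ia)<0$ for some $a$.
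\end{proof}

As in \cite{LS}, we perturb the double cover and then restore the conformal class. Admissibility allows us to control the energy to second order.

\begin{Proposition}\label{perturb}
If $u:X\to\R^r$ is admissible and $Q(u)<0$, then $X$ has a conformal immersion into $\R^{r+2}$ with $\W<8\pi$.
\end{Proposition}

\begin{proof}
For small $b\in\C$ choose diffeomorphisms $\Theta_b$ of $S^2$, smooth in $b$ and with $\Theta_0=\mathrm{id}$, as follows. Near three branch values of $N$ they are the identity, and near the fourth they are the translation by $b$ in a stereographic coordinate. Put $N_b=\Theta_b\circ N$, $Y=(N_b,\eps u)$ and
$$f_{b,\eps}=Y/|Y|:X\to S^{r+2}.$$
The following estimates are uniform for small $b$ and $\eps$.

Let $z$ be the flat coordinate centred at a point of $\Gamma$. The function $u$ is odd in $z$. So $u=O(|z|)$, $\partial\bar\partial u=O(|z|)$ and $\partial u\cdot\partial u=O(|z|^2)$. Near $z=0$ the induced metric is therefore $\Lambda|dz|^2+\re(P\,dz^2)$, with
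$$\Lambda=2|\partial N_b|^2+O(\eps^2),\qquad\Lambda\asymp|z|^2+\eps^2,\qquad P=O(\eps^2|z|^2).$$
Thus $f_{b,\eps}$ is an immersion for $\eps\neq0$, and its Beltrami coefficient differs from that of $N_b$ by $O(\eps^2)$ on all of $X$. Since $\partial\bar\partial N_b=-|\partial N_b|^2N_b$ near $z=0$, the component of $\partial\bar\partial Y$ orthogonal to $Y$ is $O(|\eps z|)$. The second derivatives of $Y$ are bounded and $P/\Lambda=O(\eps^2)$. Consequently
$$|H|\leq C\frac{|\eps z|+\eps^2}{\Lambda},\qquad|H|^2\Lambda\leq C\eps^2 .$$
So the density $\eps^{-2}\bigl((1+|H|^2)dA_{f_{b,\eps}}-dA_{N_b}\bigr)$ is uniformly bounded on $X$. As $(b,\eps)\to0$, it converges off $\Gamma$ to
$$\bigl(\tfrac14|(\Delta_N+2)u|^2+\tfrac12|du|^2-|u|^2\bigr)dA .$$
Dominated convergence and integration by parts give
\begin{equation}\label{expansion}
\W(f_{b,\eps})=8\pi+\tfrac14\eps^2Q(u)+o(\eps^2)\qquad\text{as }(b,\eps)\to0 .
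\end{equation}

Let $\tau(b,\eps)$ be the modulus of the induced marked conformal structure. It is continuous, and $\tau(b,\eps)\to\tau(b,0)$ uniformly as $\eps\to0$. The map $b\mapsto\tau(b,0)$ is a local homeomorphism, because the cross ratio of the branch values is a local coordinate on the upper half plane. By Brouwer's theorem there are $b(\eps)\to0$ with $\tau(b(\eps),\eps)=\tau(0,0)$. Now \eqref{expansion} and a stereographic projection complete the proof.
\end{proof}

\begin{Corollary}\label{below}
Every torus has a conformal immersion into $\R^5$ with $\W<8\pi$. If $\cos\theta\leq0$ and $L$ is large, then $X_{L,\theta}$ has such an immersion into $\R^4$.
\end{Corollary}

\begin{proof}
It remains to check the hypothesis of the second part of Proposition~\ref{negative} for $\Gamma=2\pi i\Z+(L+i\theta)\Z$ and $\omega_k=i\pi$. Here $\mu=1/(2L)$, and with $\varrho=e^{-L-i\theta}$ we have
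$$\wp(z)+\eta=\mu+\sum_{m\in\Z}\frac{\varrho^me^z}{(1-\varrho^me^z)^2}.$$
Indeed, both sides are elliptic with the same principal parts, and both have mean $\mu$ on the circles $t=\text{const}$. The numbers $e_k\pm\sqrt{D_k}$ are the values of $\wp$ at $e^z=i$ and $e^z=i\sqrt\varrho$. There $\wp+\eta$ equals $\mu-\frac12+O(\varrho)$ and $\mu-4\varrho+O(\varrho^2)$. The first number has modulus greater than $\mu$. The squared modulus of the second is
$$\mu^2-8\mu\re\varrho+(16+o(1))|\varrho|^2>\mu^2 .\qedhere$$
\end{proof}

\section{An energy inequality on long cylinders}

For a loop $x=\sum x_me^{im\varphi}$ of class $C^0\cap H^{1/2}$ in $\C$ put
$$\Ar(x)=-\frac12\oint\frac{\im(\bar x\,dx)}{1+|x|^2}.$$
This is the enclosed area in the metric $(1+|x|^2)^{-2}|dx|^2$, counted positively for clockwise loops. For a $W^{1,2}$--map $g:[0,\ell]\times S^1\to\C$ with boundary loops $x=g(0,\cdot)$ and $y=g(\ell,\cdot)$ of this class put
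$$\En(g)=\int\frac{|\partial g|^2+|\bar\partial g|^2}{(1+|g|^2)^2}\,dt\,d\varphi-\Ar(x)-\Ar(y).$$
Let $M$ be the middle band $[\frac\ell2,\frac\ell2+1]\times S^1$.

\begin{Energy}\label{energy}
Let $\kappa>0$. If $\eps>0$ is small and $\ell$ is large, both in terms of $\kappa$ only, then $\En(g)>0$ whenever
\begin{description}
\item[(i)] $|g|\leq\eps$ and $\sum|m|(|x_m|^2+|y_m|^2)\leq\eps^2$,
\item[(ii)] $y_{-1}=0$ and $\re(x_{-2}\bar y_{-2})\leq-\kappa\eps^2$,
\item[(iii)] $\kappa\|g\|_{L^2(M)}\leq\|\nabla g\|_{L^2(M)}$.
\end{description}
\end{Energy}

\begin{proof}
Let $\Ar_0$ and $\En_0$ be the same expressions without the denominators, so that $\Ar_0(x)=-\pi\sum m|x_m|^2$. Write $g=P_1+P_2+r$ with
$$P_1=\sum_{m\geq1}\frac{x_{-m}-e^{-m\ell}y_{-m}}{1-e^{-2m\ell}}\,e^{-mz},\qquad
P_2=\sum_{m\geq1}\frac{y_{-m}-e^{-m\ell}x_{-m}}{1-e^{-2m\ell}}\,e^{m(\bar z-\ell)},$$
and put $b=\|\nabla r\|_2$. The function $P_1+P_2$ is harmonic, and the boundary loops of $r$ have no negative modes. So their gradients are orthogonal. The mode $-m$ of $P_1+P_2$ contributes
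$$\pi m\Bigl((\coth m\ell-1)(|x_{-m}|^2+|y_{-m}|^2)-\frac{2\re(x_{-m}\bar y_{-m})}{\sinh m\ell}\Bigr)$$
to $\En_0$, and the non--negative modes contribute non--negative terms to $-\Ar_0$. By (i) and (ii),
\begin{equation}\label{flat}
\En_0(g)\geq\tfrac12b^2+(8\pi\kappa-Ce^{-\ell})\eps^2e^{-2\ell}.
\end{equation}

For almost every $\sigma$, Stokes' theorem gives
$$\tfrac12\En(g)=\int_{t<\sigma}\frac{|\bar\partial g|^2}{(1+|g|^2)^2}+\int_{t>\sigma}\frac{|\partial g|^2}{(1+|g|^2)^2}-\Ar(g(\sigma,\cdot)),$$
and likewise for $\En_0$. Averaging over $\sigma\in[\frac\ell2,\frac\ell2+1]$ we obtain
\begin{equation}\label{error}
|\En(g)-\En_0(g)|\leq C\int_{t<\ell/2+1}|g|^2|\bar\partial g|^2+C\int_{t>\ell/2}|g|^2|\partial g|^2+C\int_M|g|^3|\nabla g| .
\end{equation}
We show that each term is at most $C\eps^2(b^2+\eps^2e^{-2\ell})$, where $C$ now depends on $\kappa$. Together with \eqref{flat} this proves the claim.

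On the band at $t$, the function $P_1$ is $O(\eps e^{-t})$ in $W^{1,2}$. Since $y_{-1}=0$, the function $P_2$ is $O(\eps e^{-2(\ell-t)})$. These bounds hold in $C^1$ for $t\geq1$ and for $t\leq\ell-2$, respectively. With $|g|\leq\eps$ and $\bar\partial g=\bar\partial P_2+\bar\partial r$, this estimates the first term.

By (iii), $\|g\|_{W^{1,2}(M)}\leq C(\eps e^{-\ell/2}+b)$. If $b\leq\eps e^{-\ell/2}$, the third term is at most $C\eps^4e^{-2\ell}$ by Sobolev's inequality. Otherwise it is at most $C\eps^2b^2$, because $|g|\leq\eps$.

Finally, on the band at $t\geq\ell/2$ we have
$$\|g\|_2\leq C\bigl(\eps e^{-\ell/2}+\eps e^{-2(\ell-t)}+(1+t-\ell/2)^{1/2}b\bigr),\qquad|\partial g|\leq C\eps e^{-t}+|\nabla r| .$$
We use $|g|\leq\eps$ against $|\nabla r|^2$ and sum the remaining part over the bands. This estimates the second term of \eqref{error}.
\end{proof}

\section{Limits of long tori}

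We identify $\R^4$ with the quaternions, written as matrices $f=\left(\begin{smallmatrix}F&-\bar G\\G&\bar F\end{smallmatrix}\right)$. A star denotes the Hermitian adjoint. We put $\mathbf e=(1,0)^t$ and $\Pi=\mathbf e\mathbf e^t$. In this section $\Delta$ is the flat Laplacian, and densities are identified with measures.

Let $f$ be a conformal immersion with metric $e^{2\lambda}|dz|^2$. The matrix $\xi=\partial f$ has rank one. The Gauss map $\Ga=[\xi]$ takes values in $\PP^1\times\PP^1$, and its components $R$ and $R'$ are the images of $\xi$ and $\xi^t$ (compare \cite{HO}). We give $\PP^1$ the metric of curvature one, with area form $\omega$, and write $\Di(R)=\frac12\int|dR|^2$. Put
$$m=|H|^2dA,\qquad\nu=(|H|^2-K)dA,\qquad\nu_R=m+R^*\omega,\qquad\nu_{R'}=m+R'^*\omega .$$
After a rotation, $[\xi]=[\Pi]$ at a given point. There $R$ and $R'$ have the coordinates $\partial G/\partial F$ and $-\partial\bar G/\partial F$. Differentiation shows that $m$ is the $\bar\partial$--energy of both maps, and that
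\begin{equation}\label{gauss}
\tfrac12|dR|^2=m+\nu_R,\qquad\nu_R+\nu_{R'}=2\nu,\qquad\tfrac12|d\Ga|^2=|A|^2dA=2(m+\nu).
\end{equation}
The quaternionic inverse $f^{-1}$ has derivative $-f^{-1}\xi f^{-1}$, with image $f^{-1}R$. It follows that the $\partial$--energies $\nu_R$ and $\nu_{R'}$ are invariant under orientation preserving M\"obius transformations. Reflections exchange them. For an embedded torus the tangent and normal Euler numbers vanish, so $R$ and $R'$ have degree zero. Then
\begin{equation}\label{total}
\nu_R(X)=\nu(X)=\W(f),\qquad\Di(R)=2\W(f).
\end{equation}

Let $m_p$ be the measure $m$ of a M\"obius transform of $f$ which sends $p$ to $\infty$. Thus $m_\infty=m$, and where $f\neq p,\infty$ we have
\begin{equation}\label{inversion}
m_p=\Bigl|H+2\frac{(f-p)^\perp}{|f-p|^2}\Bigr|^2dA=m_\infty+\Delta\log|f-p|^2 .
\end{equation}

On $X_{L,\theta}$ let $\bar\lambda(t)$ be the mean of $\lambda$ over the circle $\{t\}\times S^1$. The total geodesic curvature $2\pi\bar\lambda'$ of this circle equals, up to sign and modulo $2\pi$, the holonomy of the tautological plane bundle along its Gauss image. The holonomy of a loop is bounded by a constant times its squared length. Hence
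\begin{equation}\label{holonomy}
\dist(\bar\lambda'(t),\Z)\leq C\oint|A|^2e^{2\lambda}d\varphi .
\end{equation}

From now on $f_k:X_{L_k,\theta_k}\to\R^4$ are conformal embeddings with $\W\leq8\pi$ and $L_k\to\infty$. We pass to subsequences freely and mostly omit $k$. The measure $-\Delta\lambda=K\,dA$ has bounded mass, and the gradient of the Green function of $X_{L,\theta}$ is at most $C(1+1/\dist)$. So $\lambda-\bar\lambda(t)$ is uniformly bounded in $W^{1,3/2}$ on the band at $t$. By the theorem of M\"uller and \v Sver\'ak (\cite{MS}, \cite[Section~2]{KL}), on a disc where $\int|A|^2dA$ is small, $\lambda$ is a harmonic function plus a uniformly bounded one. Thus $\lambda-\bar\lambda$ is bounded in the interior of such discs.

Consequently, for any $t_k$, the maps $f_k(t_k+\cdot)$ subconverge after dilation by $e^{-\bar\lambda(t_k)}$ and a translation. The convergence is weak in $W^{2,2}_{\mathrm{loc}}$, with locally bounded $\lambda$, off a finite exceptional subset of $\R\times S^1$, and $\bar\lambda$ converges locally uniformly. We call the limit a \emph{neck} if it is harmonic and
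\begin{equation}\label{neck}
\partial f_\infty=c_+e^z+b-c_-e^{-z},\qquad c_\pm\neq0 .
\end{equation}
Catenoids are necks, and so are the curve $(e^z,e^{-z})$ in $\C^2$ and the branched double plane $(e^z+e^{-z},0)$.

\begin{Lemma}\label{necks}
If $t_k$ is a minimum point of $\bar\lambda_k$, then the limit is a neck. Moreover, some point $p_0$ has distance bounded below from all the rescaled surfaces.
\end{Lemma}

\begin{proof}
By the monotonicity formula \cite{Si}, each surface meets only $O(r^{-2})$ cubes of a subdivision of the unit cube into cubes of side $r$. This gives $p_0$. Let $J$ be the inversion at $p_0$. The surfaces $J\circ f_k$ lie in a fixed ball and so have bounded area. By \cite[Theorem~3.1]{KL} and its proof, $h=J\circ f_\infty$ extends to a branched $W^{2,2}$--conformal immersion of the sphere $(\R\times S^1)\cup\{\pm\infty\}$. In a coordinate $\zeta$ centred at any point, $|dh|\asymp|\zeta|^{j-1}$ and $|h-h(0)|\asymp|\zeta|^j$ for some integer $j\geq1$, and the point contributes $j$ to the density of the image.

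If $h(+\infty)$ or $h(-\infty)$ were different from $J(\infty)$, then $\bar\lambda_\infty$ would tend to $-\infty$ at that end. But it has a minimum at $0$. So the density $\Theta$ at $J(\infty)$ is at least $2$. The monotonicity identity and lower semicontinuity give
$$4\pi\Theta+\W(f_\infty)=\W(h)\leq8\pi .$$
Hence $\Theta=2$ and $H=0$. So $f_\infty$ is bounded near the exceptional points, and therefore harmonic on the whole cylinder. Both ends have $j=1$, which means $|df_\infty|\asymp e^{|t|}$. This is \eqref{neck}.
\end{proof}

Put $B(s)=\{|t|\leq s\}$. Suppose that M\"obius transforms of the $f_k$, finite on $B(s)$ for large $k$, converge to a neck. Then, for bounded $p$,
\begin{equation}\label{concentration}
m_p(X\setminus B(s))\leq o(1),\qquad\nu(B(s))\geq4\pi-o(1),
\end{equation}
as first $k\to\infty$ and then $s\to\infty$. To see this, let $\chi(t)$ be a cut--off between $B(s-1)$ and $B(s)$. By \eqref{inversion},
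$$m_p(X\setminus B(s))\leq8\pi-\int\chi''\log|f-p|^2 .$$
This holds for $p\notin f(X)$, and extends to the remaining $p$ by Fatou's lemma. Also $\nu\geq\Delta\lambda$ gives $\nu(B(s))\geq\int\chi''\lambda$. On a neck, both $\log|f-p|$ and $\lambda$ equal $|t|+\text{const}+o(1)$ at either end. This proves \eqref{concentration}.

\begin{Theorem}\label{long}
Suppose that $\theta_k\to\theta\notin2\pi\Z$. Then $\cos\theta\leq0$, and only finitely many of the $f_k$ take values in a hyperplane.
\end{Theorem}

\begin{proof}
The proof has six steps. The first five show that, in suitable M\"obius coordinates, one Gauss map consists of a holomorphic and an anti--holomorphic bubble of degree two. The last step computes their interaction.

\medskip\noindent{\bf 1. The two necks.}
We apply Lemma~\ref{necks} and invert at $p_0$. For the new sequence, $m_\infty$ is concentrated near $t_k$ by \eqref{concentration}, and the limit of $\bar\lambda$ there tends to $-\infty$ at both ends. So the minimum of the new $\bar\lambda$ is at diverging distance from $t_k$, and it gives a second neck. We place the second neck at $t=0$, with $\bar\lambda(0)=0$. The first is then at $t=\ell_+$, or equivalently at $t=-\ell_-$, where $\ell_++\ell_-=L$.

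By \eqref{gauss}, \eqref{total} and \eqref{concentration}, $\W\to8\pi$, and $\int|A|^2dA$ is as small as we wish on the two cylinders between the necks, once we remove large fixed neighbourhoods of the necks. On these cylinders $\bar\lambda'$ has small oscillation, and by \eqref{neck} it is close to $+1$ and $-1$, respectively. Integration of \eqref{holonomy} shows that $\lambda-|t|$ is bounded there. Hence $\ell_+-\ell_-$ is bounded, and we may take $\ell_\pm=\ell=L/2$. Put
$$Z_\pm(s)=\{s\leq\pm t\leq\ell-s\},\quad Z(s)=Z_+(s)\cup Z_-(s),\quad\tilde B(s)=\{|t-\ell|\leq s\}.$$
We translate $f$ so that $f(z_1)=0$ at a fixed non--exceptional point $z_1\in B(1)$. For a large fixed $s_0$ we then have
\begin{equation}\label{size}
\bigl|\lambda-|t|\bigr|\leq C,\qquad|f|\leq Ce^{|t|}\qquad\text{on }Z(s_0-1).
\end{equation}
So the limit of $e^{-\ell}f(\ell+\cdot)$, which is an inverted neck, maps both ends to $0$. Therefore
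$$\tilde f=e^\ell f(\ell+\cdot)^{-1}$$
converges to a neck. Quantities belonging to $\tilde f$ carry a tilde.

Finally we subtract from $\tilde f$ its value $q_0$ at a fixed non--exceptional point of $B(1)$. This replaces $f$ by $(1-e^{-\ell}fq_0)^{-1}f$. It changes neither the limit of $f$, nor $f(z_1)=0$, nor \eqref{size} if $s_0$ is enlarged. Now $f$ is an embedding into $\R^4\cup\{\infty\}$ which takes the value $0$ in $B(1)$ and the value $\infty$ in $\tilde B(1)$. By \eqref{concentration}, the numbers
$$m_\infty(X\setminus\tilde B(s_0-1)),\qquad m_0(X\setminus B(s_0-1)),\qquad\nu(Z(s_0-1))$$
are as small as we wish. In the sequel constants do not depend on $k$ or on $s\geq s_0$. Statements about a fixed $s$ are meant for large $k$, and $o(\cdot)$ refers to $k\to\infty$.

\medskip\noindent{\bf 2. Exponential decay between the necks.}
Let $j(\sigma)$ be the integral of the density of $m_0+m_\infty+\nu$ over the two circles $|t|=\sigma$. For $s_0\leq\sigma\leq\ell-s_0$ and $s_0\leq s\leq\ell/2$ put
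$$h(\sigma)=m_\infty(B(\sigma))+m_0(X\setminus B(\sigma)),\qquad E(s)=\int_s^{\ell-s}j(\sigma)\,d\sigma .$$
By \eqref{total} and the invariance of $\nu_R$,
$$\W=h(\sigma)+\int_{B(\sigma)}R^*\omega+\int_{X\setminus B(\sigma)}\tilde R^*\omega .$$
The boundary loops of $R$ and $\tilde R$ have squared length at most $Cj(\sigma)$. By the isoperimetric inequality, both integrals lie in $4\pi\Z+O(j(\sigma))$. Since $\W-h(\sigma)$ is close to $8\pi$ and $\W\leq8\pi$, we get
$$h(\sigma)\leq8\pi-\W+h(\sigma)\leq Cj(\sigma).$$
Now $m_0(Z(s))\leq h(s)$, $m_\infty(Z(s))\leq h(\ell-s)$ and $\nu=m_\infty+\Delta\lambda$. With \eqref{holonomy} this gives
\begin{equation}\label{ode}
E(s)\leq C\bigl(j(s)+j(\ell-s)\bigr)=-CE'(s).
\end{equation}
So $E(s)\leq CE(s_0)e^{-2\gamma s}$ for some $\gamma>0$. We apply Poincar\'e's inequality to $\Ga$ and sum over bands, starting from the middle of $Z_\pm$. This gives points $P_\pm\in\PP^1\times\PP^1$, depending on $k$, with
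\begin{equation}\label{planes}
\|\dist(\Ga,P_\pm)\|_{L^8}\leq CE(s_0)^{1/2}e^{-\gamma s}\qquad\text{on every band in }Z_\pm(s).
\end{equation}
The same holds for $\tilde\Ga$ with points $\tilde P_\pm$. We rotate so that $P_+=[\Pi]$, and put
$$\delta=E(s_0)^{1/2}+\dist(P_+,P_-).$$
This number is bounded, but it may tend to zero. It is positive. Otherwise $h=0$, so $f$ would be harmonic on $B(\ell/2)$ with constant Gauss map, contrary to \eqref{concentration}. Integrating $h\leq Cj$ over $[\frac\ell2-1,\frac\ell2+1]$ we obtain
\begin{equation}\label{tiny}
m_\infty(B(s))+m_0(\tilde B(s))=o(\delta^2)\qquad\text{for fixed }s .
\end{equation}

If the position vector $f$ is tangent, then $[f^{-1}\xi f^{-1}]=[\xi^*]$. In general the distance of these two points is at most $C|f^\perp|/|f|$. On the bands at $t=s$ and $t=-s-1$ we have $|f|\asymp e^\lambda$, so by \eqref{inversion} this is at most $C\delta e^{-\gamma s}$ in $L^2$. As $s$ is arbitrary,
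\begin{equation}\label{adjoint}
\dist(\tilde P_\pm,P_\pm^*)=o(\delta).
\end{equation}

\medskip\noindent{\bf 3. Rescaled limits of the necks.}
Put $T=\operatorname{diag}(1,\delta)$ and $\xi^\circ=T^{-1}\xi T^{-1}$. The vector $\Delta f=2e^{2\lambda}H$ is normal, that is,
$$\partial F\,\Delta\bar F+\partial\bar F\,\Delta F+\partial G\,\Delta\bar G+\partial\bar G\,\Delta G=0 .$$
Hence $|\xi||\Delta F|\leq C|\Delta f|(|\xi_{12}|+|\xi_{21}|+|\xi_{22}|)\leq C\delta|\Delta f||\xi^\circ|$. This controls the entry $\bar\partial\xi^\circ_{22}$, and we obtain
$$|\bar\partial\xi^\circ|\leq V|\xi^\circ|,\qquad V=C\delta^{-1}|H|e^\lambda .$$
By \eqref{tiny}, $V\to0$ in $L^2(B(s))$. Moreover $|\xi^\circ|\leq C|\xi|(1+\dist(\Ga,P_+)/\delta)^2$. So \eqref{size} and \eqref{planes} give $\|\xi^\circ\|_4\leq Ce^{|t|}$ on the bands in $Z(s_0)$. For a cut--off $\chi$ between $B(s)$ and $B(s+1)$, the Hardy--Littlewood--Sobolev inequality gives
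$$\|\chi\xi^\circ\|_4\leq C_s\|\bar\partial(\chi\xi^\circ)\|_{4/3}\leq o(1)\|\chi\xi^\circ\|_4+C_s .$$
So $\xi^\circ$ is bounded in $L^4_{\mathrm{loc}}$, and $\bar\partial\xi^\circ\to0$ in $L^{4/3}_{\mathrm{loc}}$. Hence $\xi^\circ$ converges in $L^4_{\mathrm{loc}}(\R\times S^1)$ to a holomorphic matrix. By its growth this matrix is
$$\xi^\circ_\infty=a_+e^z+a_0-a_-e^{-z},\qquad\det\xi^\circ_\infty=0 .$$
Since $f(z_1)=0$, the functions $F$ and $G/\delta$ converge in $W^{1,4}_{\mathrm{loc}}$.

With $T_\infty=\lim T$ we have $c_\pm=T_\infty a_\pm T_\infty$, so $a_\pm\neq0$. The action of $T^{-1}$ on $\PP^1$ has Lipschitz constant at most $C/\delta$. Letting $s\to\infty$ in \eqref{planes} we find
\begin{equation}\label{lines}
[a_\pm]=\lim T^{-1}P_\pm T^{-1}.
\end{equation}
In particular $a_+$ is a multiple of $\Pi$.

Let $\langle a,a'\rangle=\det(a+a')-\det a-\det a'$. The equation $\det\xi^\circ_\infty=0$ gives $\langle a_+,a_0\rangle=0$ and $\langle a_+,a_-\rangle=\det a_0$. The first relation says $(a_0)_{22}=0$. The mean of $\xi$ over a band is half the mean of $\partial_tf$, which is a quaternion. So $(a_0)_{12}=-\overline{(a_0)_{21}}$, and $(a_0)_{11}=0$. Therefore
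\begin{equation}\label{positive}
\langle a_+,a_-\rangle=|(a_0)_{21}|^2\geq0,\quad\text{with equality only if }a_0=0 .
\end{equation}
By \eqref{tiny} and \eqref{adjoint}, this step applies to $\tilde f$ as well, with the two ends exchanged. It gives matrices $\tilde a_\pm$ and $\tilde a_0$ which satisfy \eqref{positive} and $[\tilde a_\mp]=[a_\pm^*]$.

\medskip\noindent{\bf 4. The effect of the twist.}
The mean of $e^{\mp z}\xi$ over a circle has as $t$--derivative twice the mean of $e^{\mp z}\bar\partial\xi$. By \eqref{size} and the decay of $E$, it varies by at most $Ce^{-\gamma s}$ along $Z_\pm(s)$.

We compare its values at the two ends. If a quaternionic function $ce^z+c'e^{\bar z}$ has $\det c=0$, then the coefficient of $e^{-z}$ in its inverse is $c^*/|c|^2$, where $|c|^2=\operatorname{tr}cc^*$. The variable of $\tilde f$ is $z-\ell$ on $Z_+$ and $z+\ell+i\theta_k$ on $Z_-$. Put $\rho_\pm=|c_\pm|^{-2}$. Letting $k\to\infty$ and then $s\to\infty$ we obtain $\tilde c_-=\rho_+c_+^*$ and $\tilde c_+=\rho_-e^{-i\theta}c_-^*$. Since $[\tilde a_\mp]=[a_\pm^*]$ and $c_\pm=T_\infty a_\pm T_\infty\neq0$, it follows that
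\begin{equation}\label{transport}
\tilde a_-=\rho_+a_+^*,\qquad\tilde a_+=\rho_-e^{-i\theta}a_-^* .
\end{equation}
Thus $\langle\tilde a_+,\tilde a_-\rangle=\rho_+\rho_-e^{-i\theta}\langle a_+,a_-\rangle$. By \eqref{positive} both brackets are non--negative, and $e^{i\theta}\neq1$. So both vanish, and $a_0=\tilde a_0=0$.

In particular $(a_-)_{22}=0$. As $\det a_-=0$, one of the off--diagonal entries of $a_-$ vanishes. After replacing $f$ by its transpose if necessary, we have
$$a_\pm=v_\pm\mathbf e^t,\qquad v_\pm\in\C^2,\qquad v_+\in\C\mathbf e .$$

We claim that $v_+$ and $v_-$ are linearly independent. Suppose not. Then $\dist(P_+,P_-)=o(\delta)$ by \eqref{lines}, and $G=o(\delta)$ in $W^{1,4}_{\mathrm{loc}}$. On $s_0-1\leq|t|\leq s_0+2$ the function $\lambda$ is bounded, and $\Delta f=o(\delta)$ in $L^2$ by \eqref{tiny}. We apply interior estimates on $s_0\leq|t|\leq s_0+1$. There $\nabla^2G=o(\delta)$ in $L^2$, and $\nabla^2F$ is a bounded function plus $o(\delta)$ in $L^2$. Also $\nabla G$ is bounded, $|f|\asymp1$, and
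$$|A|\leq C(|\nabla^2G|+|\nabla G||\nabla^2F|),\qquad|f^\perp|\leq C(|G|+|\nabla G|).$$
So $m_0+m_\infty+\nu$ has mass $o(\delta^2)$ on these bands. By \eqref{transport} the same argument applies to $\tilde f$. Hence $E(s_0)-E(s_0+1)=o(\delta^2)$, and \eqref{ode} gives $E(s_0)=o(\delta^2)$. This contradicts the definition of $\delta$ and proves the claim.

\medskip\noindent{\bf 5. The degree of the Gauss map on a neck.}
By step~4, $T^{-1}R$ converges locally in measure to the map $[v_+e^z-v_-e^{-z}]$, which has degree two, and $T^{-1}\tilde R$ converges to the constant $[\mathbf e]$. On $Z(s_0)$ both maps have bounded energy. By Fubini's theorem and Fatou's lemma we can choose an arbitrarily large $s$ and a subsequence with the following property. On $\partial B(s)$ the functions $T^{-1}R$, $F$ and $G/\delta$ are bounded in $W^{1,2}$ and converge to the restrictions of their limits in $C^0\cap H^{1/2}$. The same holds for $\tilde f$ on $\partial\tilde B(s)$.

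The two boundary loops of $T^{-1}R|_{B(s)}$ lie in small discs about $[v_\pm]$. We fill them in within these discs, and call the degree of the resulting map $d$. It is bounded, by \eqref{gauss}. The $\bar\partial$--energy of $T^{-1}R$ on $B(s)$ is at most $C\delta^{-2}m_\infty(B(s))=o(1)$. So its energy is $4\pi d+O(e^{-4s})+o(1)$. The energy of the limit is $8\pi+O(e^{-4s})$. By lower semicontinuity,
$$d\geq2 .$$
Let $g_\pm$ be stereographic coordinates on $\PP^1$ centred at $[Tv_\pm]$. Since $T_\infty v_\pm\neq0$, we have for small $x$
\begin{equation}\label{coordinate}
g_\pm\bigl([T(v_\pm+xv_\mp)]\bigr)=\delta\kappa_\pm x\,(1+O(x)),
\end{equation}
with $|\kappa_\pm|$ bounded above and below. So the filling discs remain small after applying $T$, and
$$\nu_R(B(s))\geq\int_{B(s)}R^*\omega\geq8\pi-Ce^{-4s}.$$

If the original surfaces lay in hyperplanes, the reflections in them would give $\nu_R=\nu_{R'}=\nu$. Then $\nu$ would have mass nearly $8\pi$ on $B(s)$ and nearly $4\pi$ on $\tilde B(s)$, contrary to \eqref{total}. This proves the second assertion of the theorem.

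\medskip\noindent{\bf 6. The interaction of the two necks.}
Suppose that $\cos\theta>0$. We move the centre of inversion in order to satisfy condition (ii) of the Energy inequality~\ref{energy}. For a quaternion $q$, the first Gauss map of $(\tilde f-q)^{-1}$ is
\begin{equation}\label{Rq}
(\tilde f-q)^*\tilde R=(1-e^{-\ell}fq)^{-1}R .
\end{equation}
By \eqref{transport}, the second row of $\tilde\xi^\circ_\infty$ vanishes. So $(\tilde f_{11},\tilde f_{12}/\delta)$ converges to a holomorphic primitive of the first row. Equivalently,
$$T^{-1}\tilde f^*T\mathbf e\longrightarrow\rho_+e^{-\bar z}v_++\rho_-e^{i\theta}e^{\bar z}v_-+v_0$$
with a constant $v_0\in\C^2$. For $w=(w_+,w_-)$ with $|w_\pm|\leq1$ define $q$ by
$$T^{-1}q^*T\mathbf e=v_0+e^{-s}(w_+v_++w_-v_-),$$
and let $R_w$ be the map \eqref{Rq}. The matrices $q$ and $T^{-1}qT$ are bounded. So are $T^{-1}fT$ on $B(s)$ and $T^{-1}\tilde f^*T$ on $\tilde B(s)$. Hence, uniformly in $w$, the map $T^{-1}R_w$ converges on $\partial B(s)$ and on $\partial\tilde B(s)$ to
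$$[v_+e^z-v_-e^{-z}]\qquad\text{and}\qquad\bigl[(\rho_+e^{-\bar z}-e^{-s}w_+)v_++(\rho_-e^{i\theta}e^{\bar z}-e^{-s}w_-)v_-\bigr],$$
respectively. In the second expression $z$ is the variable of $\tilde f$.

We identify $Z_\pm(s)$ with $[0,\ell-2s]\times S^1$ by the holomorphic coordinate $\pm z-s$. By \eqref{coordinate}, the boundary loops of $g_\pm\circ R_w$ on this cylinder are
\begin{equation}\label{loops}
\begin{split}
x^\pm&=-\delta\kappa_\pm e^{-2s}\bigl(e^{-2i\varphi}+O(e^{-2s})\bigr),\\
y^\pm&=\delta\kappa_\pm e^{-2s}\rho_\pm^{-1}\bigl(\rho_\mp e^{i\theta}e^{-2i\varphi}-w_\mp e^{-i\varphi}+O(e^{-2s})\bigr).
\end{split}
\end{equation}
The errors are measured in $C^0\cap H^{1/2}$, and $k$ is large in terms of $s$. For $y^-$ we used that the variable of $\tilde f$ on this circle is $s-i\varphi+i\theta_k$.

By step~5, the signed area of $R_w$ on $B(s)$ is $4\pi d-4\Ar(x^+)-4\Ar(x^-)$. By \eqref{size} and \eqref{Rq}, the energy of $R_w$ on $Z(s)$ is at most $CE(s)+Ce^{-2s}$, which is small. So its signed area on $Z_\pm(s)$ is $4\Ar(x^\pm)-4\Ar(y^\pm)$, without a multiple of $4\pi$. If $q$ is not on the surface, then $R_w$ has degree zero, and its signed area on $\tilde B(s)$ is $-4\pi d+4\Ar(y^+)+4\Ar(y^-)$. Energy dominates the absolute value of area. So \eqref{total} gives
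\begin{equation}\label{final}
2\W\geq16\pi+\sum_\pm\Bigl(\Di(R_w|_{Z_\pm(s)})-4\Ar(x^\pm)-4\Ar(y^\pm)\Bigr).
\end{equation}
By continuity this holds for all $w$.

On $Z_\pm(s)$ we compose $R_w$ with a $1$--Lipschitz retraction of $\PP^1$ onto a disc $|g_\pm|\leq C\delta e^{-2s}$ which contains both boundary loops. For a disc of geodesic radius $r$, such a retraction folds the annulus between the radii $r$ and $2r$ back and maps the rest to the centre. Let $g$ be the resulting function and $g_0$ its mean over the middle band. Put
$$g_w^\pm=\frac{g-g_0}{1+\bar g_0g}.$$
This is $g$ followed by a rotation of the sphere. The corresponding term in \eqref{final} is therefore at least $4\En(g_w^\pm)$. Condition (iii) of the Energy inequality holds by Poincar\'e's inequality.

The rotation changes the non--constant Fourier modes of the boundary loops by $O(\delta^3e^{-6s})$. So these modes still satisfy \eqref{loops}, and they depend continuously on $w$. The two equations $y^\pm_{-1}=0$ have the form $w=\Psi(w)$ with a continuous $\Psi=O(e^{-2s})$. By Brouwer's theorem they have a common solution. For this $w$,
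$$\re\bigl(x^\pm_{-2}\overline{y^\pm_{-2}}\bigr)=-\delta^2|\kappa_\pm|^2e^{-4s}\frac{\rho_\mp}{\rho_\pm}\bigl(\cos\theta+O(e^{-2s})\bigr).$$
Thus the Energy inequality~\ref{energy} applies with $\eps=C\delta e^{-2s}$ and with $\kappa$ independent of $s$ and $k$. For large $s$, and then large $k$, both terms in \eqref{final} are positive. This contradicts $\W\leq8\pi$.
\end{proof}

\section{Branched covers of higher genus}

Let $N:X\to S^2$ be holomorphic of degree $d$, and give $X$ the induced metric. We call $N$ \emph{extremal} if the first positive eigenvalue of $-\Delta_N$ is $2$ and its eigenspace is spanned by the components of $N$. Equivalently, the lowest eigenvalue on functions whose sums over the fibres vanish is greater than $2$. The following lemma is the argument of Li and Yau \cite{LY}.

\begin{Lemma}\label{liyau}
If $N$ is extremal, then every conformal map $f:X\to\R^n$ has $\W(f)\geq4\pi d$. Equality holds only if $f$ is $N$ followed by a M\"obius transformation.
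\end{Lemma}

\begin{proof}
We regard $f$ as a map into $S^n$. By Hersch's lemma, a M\"obius transformation achieves $\int f\,dA_N=0$. Then
$$\W(f)\geq\operatorname{area}(f)=\tfrac12\int|df|^2dA_N\geq\int|f|^2dA_N=4\pi d .$$
In the case of equality $f$ is a linear image of $N$. The linear map is an isometry, because $|f|=1$.
\end{proof}

\begin{Lemma}\label{extremal}
Extremal double covers exist in every genus $g\geq2$. In every sufficiently large genus there are extremal triple covers all of whose branch points have ramification index three.
\end{Lemma}

\begin{proof}
Nayatani and Shoda \cite[Section~2]{NS} proved that the double cover of the Bolza surface $w^2=z(z^4+1)$ has exactly one eigenvalue below $2$, and that the eigenvalue $2$ has multiplicity three. So it is extremal.

Given an extremal double cover, add two branch values in a disc of radius $r$ about a regular value. This raises the genus by one and does not change the cover outside the disc. Suppose that for a sequence $r\to0$ there are odd functions $u$ with $\int u^2=1$ and $\int|du|^2\leq2$. Away from the centre they subconverge to an odd $W^{1,2}$--function on the old cover. No $L^2$--norm is lost, since the functions $|u|$ are bounded in $W^{1,2}(S^2)$. This contradicts extremality, and the first claim follows by induction.

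For the second claim, choose a maximal $r$--separated set in $S^2$. Add at least two further points outside the discs of radius $r/4$ about its points. Assign to all $b$ points non--zero residues modulo $3$ with sum zero. This defines a cyclic triple cover of genus $b-2$. Let $u$ be a function which the generating deck transformation multiplies by $e^{\pm2\pi i/3}$. It has mean zero on the circles about a branch point. Hence $\int|u|^2\leq Cr^2\int|du|^2$ over each of the discs of radius $r/4$. The function $|u|$ descends to $S^2$, and Poincar\'e's inequality extends this estimate to the concentric discs of radius $r$. These cover $S^2$ with bounded overlap. So the lowest eigenvalue on such functions is at least $1/(Cr^2)$, which exceeds $2$ for small $r$.
\end{proof}

For double covers by tori in $\R^4$ the next lemma is due to Lamm and Sch\"atzle \cite{LS}.

\begin{Lemma}\label{smoothing}
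Let $X$ have positive genus. If $n\geq4$, or if $n=3$ and all ramification indices of $N$ are odd, then there are conformal immersions $X\to\R^n$ with $\W\to4\pi d$.
\end{Lemma}

\begin{proof}
The tangent space of Teichm\"uller space at $X$ is dual to the space of holomorphic quadratic differentials. Choose unramified points whose evaluations form a complex basis of it. For a real function $u$ supported near one of these points, the normal graph of $\sqrt\sigma\,u$ over $N$ in $S^3$ has Beltrami coefficient
$$\sigma\frac{(\bar\partial u)^2}{2|\partial N|^2}+O(\sigma^2).$$
Take for $u$ a bump of small support times a rapidly oscillating plane wave. Then the class of the leading coefficient is as close as we wish to any prescribed multiple of the evaluation. So there are finitely many functions $u_j$ with disjoint supports whose classes $\beta_j$ positively span the tangent space. Choose continuous, positively homogeneous functions $\sigma_j(v)\geq0$ with $\sum\sigma_j(v)\beta_j=v$.

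Near a branch point we have $N=(z^m/m,0)$ in a stereographic chart of $S^n$. For $n\geq4$ we replace it by the minimal immersion $(z^m/m,\eps z)$. For $n=3$ and $m=2j+1$ we use the Enneper surface
$$\bigl(z^m/m-\eps^2\bar z,\ 2\eps\re z^{j+1}/(j+1)\bigr).$$
We cut off the change in a fixed small annulus, and add the graphs of the functions $\sqrt{\sigma_j(v)}\,u_j$.

As $(v,\eps)\to0$, the resulting immersions converge smoothly to $N$ and their mean curvature in $S^n$ stays bounded. So $\W\to4\pi d$. In a chart of Teichm\"uller space their class is $v+o(|v|)$, plus a term which tends to zero uniformly with $\eps$. By Brouwer's theorem it is the class of $X$ for suitable $v(\eps)\to0$.
\end{proof}

\section{Existence of immersed minimizers}

We first collect the results on tori. Minima are taken over all conformal maps, with branch points allowed.

\begin{Theorem}\label{tori}
Let $X$ be the torus of modulus $x+iy$, with $0\leq x\leq\frac12$.
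\begin{description}
\item[(i)] For $n\geq5$ and all $x$ and $y$, the Willmore energy attains its minimum on the conformal maps $X\to\R^n$. The minimum is less than $8\pi$, and every minimizer is a smooth embedding.
\item[(ii)] The same holds for $n=3,4$ if $x=0$, and for $n=4$ if $x\geq\frac14$ and $y$ is large.
\item[(iii)] Let $n=3$ and $x>0$, or $n=4$ and $0<x<\frac14$. If $y$ is large, then the minimum is $8\pi$, and the minimizers are exactly the branched double covers of round spheres. The bound on $y$ is locally uniform in $x$.
\end{description}
\end{Theorem}

\begin{proof}
The torus is $X_{L,\theta}$ with $L=2\pi y$ and $\theta=-2\pi x$. Every rectangular class contains a torus of revolution with $\W<8\pi$ \cite[Theorem~4.5]{DMSS}. So (i) and (ii) follow from Corollary~\ref{below} and from \ref{threshold}\,(i) and (ii).

In case (iii), Theorem~\ref{long} shows that for large $y$ there is no conformal embedding with $\W\leq8\pi$, locally uniformly in $x$. By \ref{threshold}\,(i) and (iii), every conformal map with $\W\leq8\pi$ is then a branched double cover of a round sphere. These covers exist and have energy $8\pi$.
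\end{proof}

\begin{Theorem}\label{main}
For $g\geq0$ and $n\geq3$ the following are equivalent.
\begin{description}
\item[(i)] For every compact Riemann surface $X$ of genus $g$, the Willmore energy attains its minimum on the conformal maps $X\to\R^n$ at an immersion.
\item[(ii)] Either $g=0$, or $g=1$ and $n\geq5$.
\end{description}
If they hold, all minimizers are embeddings. If they fail, there is a Riemann surface of genus $g$ whose minimizers are exactly the branched double covers of round spheres.
\end{Theorem}

\begin{proof}
For $g=0$ the minimizers are the round spheres. The case $g=1$ is Theorem~\ref{tori}. For $g\geq2$ we apply Lemma~\ref{liyau} to the double covers of Lemma~\ref{extremal}.
\end{proof}

Restricting the competitors to immersions does not in general restore existence.

\begin{Corollary}
In each of the following cases there is a compact Riemann surface of genus $g$ on which the infimum of $\W$ over conformal immersions into $\R^n$ is not attained:
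\begin{description}
\item[(i)] $n=3$ and $g$ is sufficiently large;
\item[(ii)] $n=4$ and $g\geq1$;
\item[(iii)] $n\geq5$ and $g\geq2$.
\end{description}
For $n\geq4$ the infimum is attained in all other genera.
\end{Corollary}

\begin{proof}
In case (i) we take the triple covers of Lemma~\ref{extremal}. In the other cases we take the double covers of Theorem~\ref{main}. By Lemma~\ref{smoothing} the infimum is at most $12\pi$ and $8\pi$, respectively. By Lemma~\ref{liyau} and Theorem~\ref{main}, every conformal immersion has larger energy. The last statement is contained in Theorem~\ref{main}.
\end{proof}

Lamm and Sch\"atzle \cite{LS} showed that for tori in $\R^3$ an infimum over conformal immersions of at most $8\pi$ is attained. Hence for the tori of Theorem~\ref{tori}\,(iii) this infimum is greater than $8\pi$ in $\R^3$. We do not decide whether it is attained. Nor do we prove that the weak minimizers of \cite{KL,Ri} are smooth at their branch points when $g\geq2$ and $n\geq5$. Finally, the set of tori in $\R^4$ with minimum $8\pi$ is determined here only in the limit $y\to\infty$. In this limit it agrees, for $x\neq0$, with the set on which the criterion of Proposition~\ref{negative} fails. We do not know whether the two sets agree on the whole moduli space.

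\end{document}
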